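\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,bottom=2cm,top=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{main*}{Main Theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{The Golomb--Welch conjecture in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The question of which discrete cross-polytopes tile space goes back to the work of Golomb and Welch \cite{GW} on error-correcting codes. Write $|x|=|x_1|+\dots+|x_n|$, and let
\[
B=B(n,e)=\{x\in\Z^n:\ |x|\le e\}
\]
be the {\bf Lee ball} of radius $e$. We say that $B$ {\bf tiles} $\Z^n$ with a set $\Lambda\subseteq\Z^n$, or that $\Lambda$ is a {\bf perfect Lee code}, if
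\begin{equation}\label{tiling}
\one_B*\one_\Lambda=1 .
\end{equation}
Golomb and Welch found such tilings whenever $n\le2$ or $e=1$. They conjectured that there are none when $n\ge3$ and $e\ge2$.

The conjecture was proved for $n=3$ by Gravier, Mollard and Payan \cite{GMP}, for $n=4$ by \v Spacapan \cite{Sp}, and for $3\le n\le5$ by Horak \cite{H1}, who also treated $(n,e)=(6,2)$ \cite{H2}. In arbitrary dimension most of what is known concerns large radii. Golomb and Welch themselves showed that for each $n\ge3$ only finitely many radii can occur. Post \cite{Post} and Lepist\"o \cite{Lep} obtained explicit ranges for periodic codes, and Horak and Kim removed the periodicity assumption. We record the part of their result that we need.

\begin{theorem*}[Horak, Kim, 2018 \cite{HK}, after Post and Lepist\"o]
If $n\ge876$ and $e\ge\sqrt{2n+40}$, then $B(n,e)$ does not tile $\Z^n$.
\end{theorem*}

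For a fixed radius and large dimension the known results are arithmetic. They either concern special dimensions, as in Kim's work \cite{Kim} on $e=2$ with $|B|$ prime, or assume that $\Lambda$ is a lattice, as in \cite{ZG} and in the following theorem.

\begin{theorem*}[Leung, Zhou, 2020 \cite{LZ}]
If $n\ge3$, then $B(n,2)$ does not tile $\Z^n$ with a lattice.
\end{theorem*}

There is no general reduction to lattices, or even to periodic sets, since a tile of $\Z^n$ need not tile periodically \cite{GT}. As far as we know, the conjecture had been established only in a few small dimensions, and no single radius had been excluded in all large dimensions. Here we prove the following, with no assumption on $\Lambda$.

\begin{main*}
There is an absolute constant $K$ with the following property. If $n\ge3$, $e\ge2$ and $B(n,e)$ tiles $\Z^n$, then $e\ge3$ and $n<Ke$.
\end{main*}

\begin{corollary}\label{cor}
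The Golomb--Welch conjecture is true for every radius in all sufficiently large dimensions, and for radius $2$ in all dimensions. It can fail for at most finitely many pairs $(n,e)$.
\end{corollary}

The constant $K$ is effective but enormous, and we do not settle the finitely many remaining pairs.

Our first step resembles the method by which Gravin, Kolountzakis, Robins and Shiryaev \cite{GKRS}, building on \cite{GRS}, studied multiple tilings by polytopes. They replace the tile by signed {\em leg measures} on its boundary, each of which tiles at level $0$, impose all of these equations at once, and then use that the translates carry integer weights. The Lee ball has analogous measures. In \cite{GKRS} integrality enters through the Fourier transform and the idempotent theorem. Here it enters directly, as a congruence modulo $e+1$.

The congruence forces a certain nonnegative integer, attached to points next to a tile, to be at least $e$. We compute its average and find about $e-e/(2n)$. This rules out some residues of $2n+1$ modulo $e+1$, and a second moment rules out the others. Playing a congruence against an average is in the spirit of the bounds of Johnson \cite{J} and van Wee \cite{vW}, and counting nearby codewords by their shape is Horak's method \cite{H1,H2}. For $e=2$ we also use two congruences, modulo $3$ and $5$, which Leung and Zhou \cite{LZ} introduced for lattices.

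The argument is divided into short steps. In \S\ref{sec:cong} we derive the congruence, and in \S\ref{sec:steiner} we turn it into two inequalities for a Steiner system formed by the neighbours of one tile. In \S\ref{sec:model} we construct a fractional Steiner system for which everything can be computed, and in \S\ref{sec:close} we show that the true system is close to it. In \S\ref{sec:high} these facts are combined for $e\ge3$. Radius $2$ is treated in \S\ref{sec:two}, which ends with the proofs of the Main Theorem and its corollary.

\section{Preliminaries}\label{sec:prelim}

Throughout, $e\ge2$ and \eqref{tiling} holds. The points of $\Lambda$ are called {\bf codewords}. Distinct codewords are at distance at least $2e+1$. We put
\[
f=\one_\Lambda,\qquad k=e+1,\qquad r\equiv-(2n+1)\pmod k,\quad 0\le r\le e,
\]
and we let $U$ be the set of the $2n$ vectors of norm $1$.

\begin{definition}
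Let $x$ be an integer vector. Its {\bf length} $\ell(x)$ is its number of nonzero coordinates, and its {\bf excess} is $d(x)=|x|-\ell(x)$. Its {\bf shape} is the partition of $|x|$ formed by the nonzero $|x_i|$. We write $y\le x$ if every $y_i$ lies between $0$ and $x_i$.
\end{definition}

We use $|\cdot|$, $\ell$ and $d$ for partitions as well, and write for instance $32^21^3$ for $(3,2,2,1,1,1)$.

Let $s_j$ be the number of points of norm $j$ in $\Z^n$, and let $A_\ell=2^\ell\binom n\ell$. Exactly $A_\ell\binom{j-1}{\ell-1}$ points have norm $j$ and length $\ell$. Hence, for $j\ge3$,
\begin{equation}\label{moments}
\sum_{|x|=j}d(x)=(j-1)s_{j-1},\qquad \sum_{|x|=j}d(x)(d(x)-1)=(j-1)(j-2)s_{j-2}.
\end{equation}
For fixed $j$ we have $s_j\sim A_j\asymp n^j$. If $n\ge24k$ and $1\le j\le k$, then
\begin{equation}\label{growth}
s_j\ge A_j,\qquad A_j\ge\frac nkA_{j-1},\qquad s_j\ge\frac nks_{j-1}.
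\end{equation}
For the last inequality, note that a point of norm $j-1$ has at least $n$ neighbours of norm $j$, while a point of norm $j$ has at most $k$ neighbours of norm $j-1$.

We fix a positive, translation-invariant linear functional $M$ on the bounded functions on $\Z^n$, such as a generalized limit of averages over cubes. We scale it so that $M(f)=1$. Then $M(g*f)=\sum_xg(x)$ for finitely supported $g$, and in particular $M(1)=|B|$.

The next lemma is a case of the well-known dilation lemma (see \cite{Tij} and the survey \cite{Gr}).

\begin{lemma}\label{lm:dilation}
If $j$ is a power of $2$, then $jB=\{jx:x\in B\}$ tiles with $\Lambda$.
\end{lemma}

\begin{proof}
Suppose that $F$ tiles with $\Lambda$ and that $|F|$ is odd, as $|B|$ is. Modulo $2$ we have $\one_{2F}\equiv\one_F*\one_F$, so $g=\one_{2F}*f$ is everywhere odd. Thus $g\ge1$, and $\one_F*g=|F|$ forces $g=1$. Now iterate.
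\end{proof}

\section{The leg measures of a Lee ball give a congruence}\label{sec:cong}

\begin{definition}
For $u\in U$, the {\bf leg measure} of $B$ in direction $u$ is $\mu_u=(\delta_u-\delta_0)*\one_B$.
\end{definition}

It equals $+1$ on the cap $(B+u)\setminus B$ and $-1$ on the opposite cap $B\setminus(B+u)$. By \eqref{tiling} it tiles at level $0$, that is, $\mu_u*f=0$.

Call $x$ a {\bf boundary point} if its distance from $\Lambda$ is exactly $e$, and define
\[
D(x)=\sum_{c\in\Lambda,\ e\le|x-c|\le k}d(x-c).
\]
If $x$ is at distance less than $e$ from a codeword, then all other codewords are at distance at least $e+2$. So $D$ vanishes except at boundary points.

\begin{lemma}\label{lm:cong}
Let $x$ be a boundary point with exactly $t$ codewords within distance $k$. Then
\begin{equation}\label{legs}
\sum_{c\in\Lambda,\ |x-c|\le k}\ell(x-c)=2n,
\end{equation}
and $D(x)=kt-2n-1$. In particular $D(x)\equiv r\pmod k$.
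\end{lemma}

\begin{proof}
A point $a$ has $\ell(a)$ neighbours of smaller norm and $2n-\ell(a)$ of larger norm. Therefore $\sum_u\mu_u(a)$ equals $\ell(a)$ if $|a|=k$, equals $\ell(a)-2n$ if $|a|=e$, and vanishes otherwise. Exactly one codeword is at distance $e$ from $x$, so adding the equations $(\mu_u*f)(x)=0$ gives \eqref{legs}. The $t$ distances $|x-c|$ add up to $kt-1$, and subtracting \eqref{legs} gives $D(x)$.
\end{proof}

\section{The neighbours of a tile form a Steiner system}\label{sec:steiner}

From here to the end of \S\ref{sec:high} we assume that $e\ge3$ and $n\ge24k$.

To handle two consecutive spheres at once we add a parity coordinate. Let $\cP=\{0,1\}\times\Z^n$, with elements $y=(y_0,\bar y)$. Norm, length, excess, shape and order are those of $\Z^{n+1}$. Let $\cP_j$ be the set of elements of norm $j$. The map $y\mapsto\bar y$ is a bijection from $\cP_j$ onto the points of $\Z^n$ of norm $j-1$ or $j$, and it preserves the excess.

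Translate $\Lambda$ so that $0\in\Lambda$. A {\bf block} is an element $\lambda\in\cP_{2k}$ with $\bar\lambda\in\Lambda$. Let $N(y)$ be the number of blocks $\lambda\ge y$, and for $a\in\cP_k$ put
\[
\Delta(a)=kN(a)-\bigl(2n+k-\ell(a)\bigr).
\]

\begin{lemma}\label{lm:steiner}
We have $N(\nu)=1$ for all $\nu\in\cP_{k+1}$. If $a\in\cP_k$, then $\bar a$ is a boundary point and $D(\bar a)=d(a)+e+\Delta(a)$.
\end{lemma}

\begin{proof}
Let $y\in\cP_j$ with $j\in\{k,k+1\}$, and let $c\ne0$ be a codeword. We claim that $|c-\bar y|\le2k-j$ if and only if $c=\bar\lambda$ for a block $\lambda\ge y$. The ``if'' part is clear. Conversely, if $|c-\bar y|\le2k-j$, then
\[
2k-1\le|c|\le|\bar y|+|c-\bar y|\le2k-y_0 .
\]
The two middle terms have the same parity, so they are equal, which means that $\bar y\le c$. Moreover $|c|=2k-1$ if $y_0=1$. This proves the claim.

For $j=k+1$ it says that $N(\nu)$ counts the tiles containing $\bar\nu$, because $\bar\nu\notin B$. For $j=k$ it says that $N(a)+1$ codewords, including $0$, lie within distance $k$ of $\bar a$. None of them is closer than $e$, so Lemma~\ref{lm:cong} applies with $t=N(a)+1$.
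\end{proof}

Define
\[
G(r)=r(e-1-r)s_e+(2r-e)(e-1)s_{e-1}-(e-1)(e-2)s_{e-2}.
\]

\begin{lemma}\label{lm:ineq}
The codeword placed at the origin can be chosen so that
\begin{enumerate}
\item $\Delta(a)\ge0$ for all $a\in\cP_k$ with $d(a)\equiv r+1\pmod k$;
\item $\sum_{a\in\cP_k}d(a)\Delta(a)\ge G(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds for every choice. The codeword $0$ contributes $d(a)$ to $D(\bar a)$, so $D(\bar a)-d(a)$ is nonnegative. It is congruent to $-1$ modulo $k$, hence at least $e$.

At boundary points we have $(D-r)(D-r-k)\ge0$ by Lemma~\ref{lm:cong}. The indicator function of the boundary points has mean $s_e$, and $M(D)=\sum d(a)$, where sums run over $a\in\cP_k$. Hence
\[
M(D^2)\ge(2r+k)\sum d(a)-r(r+k)s_e .
\]
By translation invariance $M(D^2)=M(fh)$, where $h(c)=\sum d(a)D(c+\bar a)$. As $h$ takes finitely many values, some codeword $c$ has $h(c)\ge M(D^2)$. Place it at the origin. Then Lemma~\ref{lm:steiner} gives
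\[
\sum d(a)\Delta(a)\ge2r\sum d(a)-\sum d(a)(d(a)-1)-r(r+k)s_e .
\]
By \eqref{moments}, with $j=e$ and $j=k$, the right side is $G(r)$.
\end{proof}

We fix such an origin.

\section{A fractional Steiner system}\label{sec:model}

\begin{lemma}\label{lm:model}
There is a real function $w^*$ on $\cP_{2k}$, with $|w^*|\le e!/n^e$, such that
\[
N^*(y)=\sum_{\lambda\ge y}w^*(\lambda)\qquad\text{and}\qquad\Delta^*(a)=kN^*(a)-\bigl(2n+k-\ell(a)\bigr)
\]
have the following properties.
\begin{enumerate}
\item $N^*(\nu)=1$ for all $\nu\in\cP_{k+1}$.
\item For $a\in\cP_k$ we have $\Delta^*(a)=0$ if $a_0=1$, and $\Delta^*(a)\le-e/(4n)$ if $a_0=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be a function on $\{0,\dots,2k\}$, and put $(\cL g)(\ell)=2(n-\ell)g(\ell+1)+\ell g(\ell)$. For $y\in\Z^n$ of length $\ell\le2k-j$, the sum
\[
g_j(\ell)=\sum_{z\in\Z^n,\ z\ge y,\ |z|=|y|+j}g(\ell(z))
\]
depends only on $\ell$. For each $z$ in it there are $j$ vectors $y'$ with $y\le y'\le z$ which differ from $y$ in exactly one coordinate. Grouping the pairs $(y',z)$ by $i=|y'|-|y|$ gives $jg_j=\sum_{i=1}^j\cL g_{j-i}$. Subtracting two consecutive identities, we get
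\begin{equation}\label{rec}
(j+1)g_{j+1}=(j+\cL)g_j\qquad\text{for }\ell\le2k-j-1 .
\end{equation}

We run this recursion backwards. Given $h$ on $\{0,\dots,2k\}$ with $|h|\le1$, set $h^{(e)}=h$. For $j=e-1,\dots,0$ define $h^{(j)}(0)=0$ and
\begin{equation}\label{back}
h^{(j)}(\ell+1)=\frac{(j+1)h^{(j+1)}(\ell)-(j+\ell)h^{(j)}(\ell)}{2(n-\ell)},\qquad0\le\ell<2k .
\end{equation}
Since $n+3k\le2(n-2k)$, induction on $\ell$ shows that $\|h^{(j)}\|_\infty\le\frac{j+1}n\|h^{(j+1)}\|_\infty$. Thus $g=h^{(0)}$ satisfies $|g|\le e!/n^e$, and by \eqref{rec} we have $g_j=h^{(j)}$ for $j\le e$ and $\ell\le2k-j$.

Let $\alpha$ be the function $g$ obtained from $h=1$, and let $\tau$ be the corresponding $h^{(e-1)}$. By \eqref{back} and the bound just proved,
\[
(e-1+\cL)\tau=e,\qquad\frac e{4n}\le\tau(\ell)\le\frac en\quad\text{for }\ell\ge1 .
\]
Let $\beta$ be the function $g$ obtained from $h=1-\tau$. Put $w^*(\lambda)=\alpha(\ell(\bar\lambda))$ if $\lambda_0=1$, and $w^*(\lambda)=\beta(\ell(\bar\lambda))$ if $\lambda_0=0$.

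Below, functions are evaluated at $\ell=\ell(\bar\nu)$ or $\ell=\ell(\bar a)$. If $\nu_0=1$ then $N^*(\nu)=\alpha_e=1$, and if $\nu_0=0$ then $N^*(\nu)=\alpha_{e-1}+\beta_e=1$. If $a_0=1$, then $\ell(a)=\ell+1$ and
\[
kN^*(a)=k\alpha_k=(e+\cL)1=e+2n-\ell ,
\]
so $\Delta^*(a)=0$. If $a_0=0$, then $\ell(a)=\ell\ge1$ and
\[
kN^*(a)=k\alpha_e+k\beta_k=k+(e+\cL)(1-\tau)=k+2n-\ell-\tau ,
\]
so $\Delta^*(a)=-\tau(\ell)$.
\end{proof}

Let $w$ be the indicator function of the blocks minus $w^*$. For a partition $\pi$ with $k\le|\pi|\le2k$ put
\[
X(\pi)=\sum_{y\in\cP\text{ of shape }\pi}\ \sum_{\lambda\ge y}w(\lambda),\qquad\text{and let}\qquad E=\sum_{|\pi|=k}|X(\pi)| .
\]
By Lemmas \ref{lm:steiner} and \ref{lm:model},
\begin{equation}\label{null}
X(\pi)=0\qquad\text{whenever }|\pi|=k+1 .
\end{equation}
One level lower, the two systems are forced to disagree.

\begin{corollary}\label{cor:lower}
We have
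\begin{gather}
8kX(\pi)\ge A_{\ell(\pi)-1}\qquad\text{if }|\pi|=k\text{ and }d(\pi)\equiv r+1\pmod k,\label{first}\\
k\sum_{|\pi|=k}d(\pi)X(\pi)\ge G(r).\label{second}
\end{gather}
\end{corollary}

\begin{proof}
The sum of $\Delta(a)-\Delta^*(a)$ over the $a$ of shape $\pi$ is $kX(\pi)$, and $\Delta^*\le0$. So \eqref{second} follows from Lemma~\ref{lm:ineq}(2). At least $A_{\ell(\pi)}$ elements $a$ of shape $\pi$ have $a_0=0$. For $\pi$ as in \eqref{first}, Lemma~\ref{lm:ineq}(1) and \eqref{growth} therefore give $kX(\pi)\ge\frac e{4n}A_{\ell(\pi)}\ge\frac18A_{\ell(\pi)-1}$.
\end{proof}

A partition as in \eqref{first} always exists. It has length $k$ if $r=e$, and length $e-r$ otherwise.

\section{The Steiner system is close to the fractional one}\label{sec:close}

Fix an integer $q$ with $1\le q<k$. Call a partition $\sigma$ {\bf heavy} if $k+2\le|\sigma|\le2k$ and fewer than $q$ of its parts equal $1$. Let $H$ be the sum of $|X(\sigma)|$ over the heavy partitions.

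\begin{theorem}\label{th:close}
With $L=\lfloor(k+1+q)/2\rfloor$ we have
\[
E\le2\,(1+3k/q)^{4k}H\qquad\text{and}\qquad H\le2\cdot24^kA_L .
\]
\end{theorem}

\begin{proof}
Count, with weight $w(\lambda)$, the triples $y\le y'\le\lambda$ in which $y$ has shape $\pi$ and $y'$ differs from $y$ in exactly one coordinate. This gives
\begin{equation}\label{newton}
(2k-|\pi|)X(\pi)=\sum_{\pi'}c(\pi',\pi)X(\pi').
\end{equation}
Here $c(\pi',\pi)$ is the number of ways to obtain $\pi$ by decreasing one part of $\pi'$, possibly to zero, so that $\sum_\pi c(\pi',\pi)\le2k$.

Put $\Phi(\pi)=|\pi|-2\ell(\pi)$, so $-2k\le\Phi<2k$. One of the partitions $\pi'$ in \eqref{newton} is $\pi$ with a new part $1$. It has $\Phi(\pi')=\Phi(\pi)-1$, and its coefficient is its number of parts equal to $1$. Every other $\pi'$ arises by enlarging a part or by adding a part of size at least $2$, and so has $\Phi(\pi')\ge\Phi(\pi)$.

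Let $\Sigma_j$ be the sum of $|X(\sigma)|$ over the partitions with $k+1\le|\sigma|\le2k$ which are heavy or have $\Phi(\sigma)\ge j$. Consider a nonzero term that occurs in $\Sigma_j$ but not in $\Sigma_{j+1}$. Then $\sigma$ is not heavy, $\Phi(\sigma)=j$, and $|\sigma|\ge k+2$ by \eqref{null}. Remove a part $1$ from $\sigma$ to get $\pi$. By \eqref{newton},
\[
q|X(\sigma)|\le k|X(\pi)|+\sum_{\pi'\ne\sigma}c(\pi',\pi)|X(\pi')| .
\]
All partitions on the right occur in $\Sigma_{j+1}$, and distinct $\sigma$ give distinct $\pi$. Summing, we obtain $\Sigma_j\le(1+3k/q)\Sigma_{j+1}$. Now $\Sigma_{2k}=H$, while \eqref{newton} for $|\pi|=k$ gives $E\le2\Sigma_{-2k}$. This proves the first inequality.

If $\nu\in\cP_{k+1}$, each $\lambda\in\cP_{2k}$ above $\nu$ is obtained by adding $e$ unit vectors, chosen with repetition from at most $2n+1$. There are at most $(3n)^e/e!$ such $\lambda$, whence
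\begin{equation}\label{variation}
\sum_{\lambda\ge\nu}|w(\lambda)|\le1+3^e\le3^k .
\end{equation}
Let $y$ have heavy shape. By deleting some coordinates and shortening at most one, we find $\nu\le y$ in $\cP_{k+1}$ with at most $q$ coordinates of absolute value $1$. Then $\ell(\nu)\le L$. There are at most $2^{k+1}A_L$ elements of $\cP_{k+1}$ of length at most $L$, and at most $4^k$ elements $y$ lie below any $\lambda\in\cP_{2k}$. Hence $H\le4^k\cdot3^k\cdot2^{k+1}A_L$.
\end{proof}

\section{Balls of radius at least three do not tile in high dimension}\label{sec:high}

\begin{theorem}\label{th:high}
There is an absolute constant $K$ such that $B(n,e)$ does not tile $\Z^n$ if $e\ge3$ and $n\ge Ke$.
\end{theorem}

\begin{proof}
We show that a tiling with $n\ge24k$ and $k\ge48$ has $n\le10^{96}k$, and then that $n$ is bounded for each fixed $e\ge3$.

\medskip\noindent{\bf Large radii.}
Let $k\ge48$ and $q=\lceil k/4\rceil$. Theorem~\ref{th:close} gives
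\[
8k^2E\le32k^2(24\cdot13^4)^kA_L\le10^{6k}A_L,\qquad L\le5k/8+1 .
\]
We claim that $8k^2E\ge A_{L'}$, where $L'=\lceil3k/4\rceil-2$. If $r=e$ or $r\le k/4$, this follows from \eqref{first}. If $k/4<r\le e-1$, it follows from \eqref{second} once we know that $G(r)\ge s_{e-1}$. Since $G$ is concave in the real variable $r$, it is enough to check the endpoints, and by \eqref{growth}
\[
G(k/4)\ge\tfrac18k^2s_e-2k^2s_{e-1}\ge s_{e-1},\qquad G(e-1)=(e-1)(e-2)(s_{e-1}-s_{e-2})\ge s_{e-1}.
\]
As $L'-L\ge k/8-3\ge k/16$, we get $(n/k)^{k/16}\le A_{L'}/A_L\le10^{6k}$. Thus $n\le10^{96}k$.

\medskip
From now on $e$ is fixed, $n$ is large, $q=1$, and implied constants depend only on $e$. Corollary~\ref{cor:lower} gives
\begin{equation}\label{lower}
E\gg n^{e-1}\ \text{ for all }r,\qquad E\gg n^e\ \text{ if }r\notin\{0,e-1\}.
\end{equation}
Here we used \eqref{first} for $r=0$ and $r=e$, and \eqref{second} for the other residues. If $e$ is odd, then $k$ is even and $r$ is odd, so the second bound applies. On the other hand, Theorem~\ref{th:close} gives
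\begin{equation}\label{upper}
E=O\bigl(n^{\lfloor k/2\rfloor+1}\bigr).
\end{equation}

\medskip\noindent{\bf Radii $e\ge5$.}
The exponent in \eqref{upper} is at most $e-2$ if $e\ge6$, and it is $4$ if $e=5$. Both contradict \eqref{lower}.

\medskip
For the two remaining radii we use three estimates.
\begin{enumerate}
\item[(a)] The sum of $|w^*(\lambda)|$ over all $\lambda$ of length at most $e+2$ is $O(n^2)$, by Lemma~\ref{lm:model}.
\item[(b)] The sum of $|w(\lambda)|$ over all $\lambda$ lying above some $\nu\in\cP_{k+1}$ of length at most $2$ is $O(n^2)$, by \eqref{variation}.
\item[(c)] Only $O(n^2)$ blocks have $e$ or more coordinates of absolute value at least $2$. Indeed, such a block has $\bar\lambda\in z+2B$ for some $z$ with $|z|\le2$, and $z$ determines $\lambda$ by Lemma~\ref{lm:dilation}.
\end{enumerate}

\medskip\noindent{\bf Radius $3$.}
Let $\lambda\in\cP_8$ lie above an element $y$ of heavy shape. If $\ell(y)\le2$, then $\lambda$ is covered by (b). Otherwise $\lambda$ has three coordinates of absolute value at least $2$, hence length at most $5$, and it is covered by (a) and (c). So $H=O(n^2)$, and $E=O(n^2)$ by Theorem~\ref{th:close}. This contradicts $E\gg n^3$.

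\medskip\noindent{\bf Radius $4$.}
By \eqref{lower} and \eqref{upper} we have $r=0$ or $r=3$. Corollary~\ref{cor:lower} then says that one of the two numbers
\begin{equation}\label{four}
X(21^3),\qquad\sum_{|\sigma|=5}d(\sigma)X(\sigma)
\end{equation}
is positive and $\gg n^3$.

We have $X(\sigma)=\sum_{|\pi|=10}\binom\pi\sigma X(\pi)$, where $\binom\pi\sigma$ counts the vectors of shape $\sigma$ below a vector of shape $\pi$. Regard \eqref{null} as a linear system in the $X(\pi)$, $|\pi|=10$. The equation for $\sigma$ involves $\sigma$ with four new parts $1$, and otherwise only shorter partitions. So the system is triangular. It expresses the $X(\pi)$ for which $\pi$ has at least four ones in terms of the others, with coefficients independent of $n$.

Suppose that $|\pi|=10$ and $\pi$ has at most three ones. Then $\ell(\pi)\le6$, so (a) applies. Unless $\pi=32^21^3$, either its two largest parts add up to at least $6$, or it has four parts of size at least $2$. In these cases $X(\pi)=O(n^2)$ by (b) or (c). Write $X(32^21^3)=105\xi$. A number of blocks is nonnegative, so (a) gives $\xi\ge-O(n^2)$.

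The following table lists $\binom\pi\sigma$. Its last line gives the solution of the system, up to errors $O(n^2)$, and its last column gives the resulting $X(\sigma)$.
\[
\begin{array}{c|rrrrrr|r}
\sigma\ \backslash\ \pi&32^21^3&2^31^4&321^5&31^7&2^21^6&21^8&X(\sigma)\\ \hline
2^3&1&1&0&0&0&0&0\\
321&8&0&5&0&0&0&0\\
31^3&10&0&20&35&0&0&0\\
2^21^2&18&30&10&0&15&0&0\\
21^4&15&45&30&35&70&70&0\\ \hline
21^3&30&60&40&35&70&56&-112\xi\\
2^21&12&15&5&0&6&0&21\xi\\
31^2&10&0&15&21&0&0&-84\xi\\
32&2&0&1&0&0&0&42\xi\\ \hline
X(\pi)&105\xi&-105\xi&-168\xi&66\xi&196\xi&-112\xi&
\end{array}
\]
The equation for $1^6$ only determines $X(1^{10})$, which does not enter \eqref{four}. Apart from $1^5$ and $1^6$, the omitted partitions of $5$ and $6$ fit below none of the listed $\pi$. Hence the remaining equations hold with all other unknowns equal to $0$, and by uniqueness those unknowns are $O(n^2)$.

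Since $-112+2\cdot21-2\cdot84+3\cdot42=-112$, both numbers in \eqref{four} equal $-112\xi+O(n^2)$. They are therefore bounded above by $O(n^2)$, a contradiction.
\end{proof}

\section{Balls of radius two do not tile in any dimension $n\ge3$}\label{sec:two}

For $e=2$ the estimates of \S\ref{sec:close} are too weak. In compensation, Lemma~\ref{lm:dilation} gives the second moments we need almost exactly.

\begin{theorem}\label{th:two}
If $n\ge3$, then $B(n,2)$ does not tile $\Z^n$.
\end{theorem}

\begin{proof}
The case $n=4$ is known \cite{Sp,H1}, and we exclude it. Put $m=2n+1$, so that $|B|=(m^2+1)/2$, and write $\langle g,h\rangle=M(gh)$. {\em Almost everywhere} will mean outside a set whose indicator function has mean $0$. A bounded, nonnegative, integer-valued function of mean $0$ vanishes almost everywhere.

Let $T_j$ be the self-adjoint operator of convolution with $\delta_0+\sum_{u\in U}\delta_{ju}$, and set
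\[
f_j=T_jf,\qquad P=T_1T_2f,\qquad Q=T_1T_4f,\qquad V=Q+f_5 .
\]
Then $\langle f_j,1\rangle=m$ and $\langle P,1\rangle=\langle Q,1\rangle=m^2$. Comparing kernels, we see that $f\le f_j$, $f_3\le P$ and $f_3,f_5\le Q$.

The kernel of $T_j^2+T_{2j}$ is $2\cdot\one_{jB}+2n\delta_0$, and the kernels of $T_j$ and $T_{2j}$ are supported in $jB$. By Lemma~\ref{lm:dilation} the functions $f_1,f_2,f_4,f_8$ take only the values $0$ and $1$, so $Q\le m$, and
\begin{equation}\label{square}
T_j^2f=2nf-f_{2j}+2,\qquad f_jf_{2j}=f\qquad(j=1,2,4).
\end{equation}
Moving operators across the inner product and using \eqref{square}, we find
\begin{equation}\label{products}
\begin{aligned}
\langle P,P\rangle&=\langle T_1^2f,T_2^2f\rangle=3m^2-4m+2,\\
\langle Q,Q\rangle&=\langle T_1^2f,T_4^2f\rangle=3m^2-4m+1+\langle f_2,f_8\rangle,\qquad1\le\langle f_2,f_8\rangle\le m,\\
\langle P,Q\rangle&=\langle T_1^2f,T_2T_4f\rangle=2n-\langle T_2^2f,f_4\rangle+2m^2=2m^2-m,\\
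\langle f_1,Q\rangle&=\langle T_1^2f,f_4\rangle=3m-2 .
\end{aligned}
\end{equation}

The indicator function of the boundary points is $b=1-f_1$. The pair $(P,f_3)$ equals $(1,1)$ at codewords and $(2,0)$ at their neighbours. Hence
\begin{equation}\label{bsums}
\langle b,1\rangle=2n^2,\qquad\langle b,f_3\rangle=2n,\qquad\langle b,P\rangle=4n^2,\qquad\langle b,P^2\rangle=12n^2-4n .
\end{equation}
At a boundary point $x$, let $p$ be the number of codewords $c$ such that $x-c$ has shape $21$. Then $P=f_2+p+f_3$ and $D=f_2+p+2f_3$, while \eqref{legs} gives $(2-f_2)+2p+f_3\le2n$. By Lemma~\ref{lm:cong} we therefore have, at boundary points,
\begin{equation}\label{mod3}
P+f_3\equiv n-1\pmod3,\qquad2P-f_3\le m .
\end{equation}
Finally, \eqref{square} gives $T_1^4f=2nmf-4nf_2-f_4+2m^2$. Since $T_1^5\equiv T_5$ modulo $5$, we have everywhere
\begin{equation}\label{mod5}
V\equiv nP+2m^3+2nmf_1\pmod5 .
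\end{equation}

\medskip\noindent{\bf Case 1: $3\mid n$.}
At boundary points $P+f_3\ge2$, so by \eqref{mod3} and $f_3\le P$,
\[
m(P+f_3-2)\ge(2P-f_3)(P+f_3-2)\ge2P^2-4P+2f_3 .
\]
By \eqref{bsums} this gives $2nm\ge8n^2-4n$, which is false for $n\ge2$.

\medskip\noindent{\bf Case 2: $5\mid n$.}
Now $m\equiv1$ and $V\equiv2$ modulo $5$, so $V\ge2$. We compute
\[
\langle V-2,1\rangle=2n,\qquad\langle V-2,f_1\rangle=2n+\langle f_5-f,f_1\rangle .
\]
Thus $\langle V-2,b\rangle+\langle f_5-f,f_1\rangle=0$. Almost everywhere, then, $V=2$ at boundary points and $f_5=f$ at all other points. In particular $V=2$ almost everywhere on $\{f_5>f\}$.

We claim that $Q(c)\le n+1$ for almost every codeword $c$. We have $Q(c)=1+\sum_{v\in U}f_4(c+v)$. If $f_4(c+v)=1$, then $c+v=c'+4u$ for some $c'\in\Lambda$ and $u\in U$. As codewords are at distance at least $5$, we have $u\ne v$, and distinct $v$ give distinct $u$. At the point $c+v+u=c'+5u$ we have $f_5>f$, and so
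\[
2=V(c+v+u)\ge f_4(c+v)+f_4(c+u)+1 .
\]
Hence $f_4(c+u)=0$. So at most half of the $v\in U$ have $f_4(c+v)=1$, as claimed.

At almost every codeword, then, $m-Q\ge n\ge5$. At almost every neighbour of a codeword, $m-Q=m-V$ is nonnegative and congruent to $4$ modulo $5$. It follows that $\langle V-2,m-Q\rangle\ge4\cdot2n$. But $\langle f_5,Q\rangle\ge m$, so \eqref{products} gives
\[
\langle V-2,m-Q\rangle=2nm-\langle Q,Q\rangle-\langle f_5,Q\rangle+2m^2\le4n,
\]
a contradiction.

\medskip
In the remaining cases we use the following remark. Suppose that $Y$ is the indicator function of a set of boundary points on which $V\ge3$. Since $\langle Y,f_5\rangle\le\langle f_5-f,1\rangle=2n$, we have
\begin{equation}\label{Y}
3\langle Y,1\rangle\le\langle Y,Q\rangle+2n .
\end{equation}

\medskip\noindent{\bf Case 3: $n\equiv2\pmod3$ and $5\nmid n$.}
By \eqref{mod3} and $0\le f_3\le P$, the function $b\cdot\bigl((P-1)(P-4)+2f_3\bigr)$ is nonnegative. By \eqref{bsums} its mean is $0$. So $(P,f_3)$ is $(1,0)$, $(3,1)$ or $(4,0)$ at almost every boundary point. The indicator function $Y$ of $\{P=4\}$ therefore satisfies $3Y=P-2f_3-1-f_1+3f$ almost everywhere. This gives $3\langle Y,1\rangle=2n(n-2)$ and, by \eqref{products},
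\[
3\langle Y,Q\rangle=m^2-4m+2-2\langle f_3-f,Q\rangle+\langle f,Q\rangle\le m^2-4m+2-4n+m=2n(2n-3).
\]
Where $P=4$, \eqref{mod5} gives $V\equiv3,3,3,4$ for $n\equiv1,2,3,4\pmod5$ respectively. So \eqref{Y} applies and yields $n\le6$. But $n\ge8$ in this case.

\medskip\noindent{\bf Case 4: $n\equiv1\pmod3$ and $5\nmid n$.}
Here $n\ge7$. This time $b\cdot\bigl(P(P-3)+2f_3\bigr)$ is nonnegative and has mean $0$. So $(P,f_3)$ is $(0,0)$, $(2,1)$ or $(3,0)$ at almost every boundary point.

Suppose first that $n\equiv1$ or $4\pmod5$. Where $P=0$ we have $V\equiv4$ or $3$ respectively. The indicator function $Y$ of $\{P=0\}$ satisfies $3Y=3-P-f_3-f_1$ almost everywhere, so
\[
3\langle Y,1\rangle=2n(n-1),\qquad3\langle Y,Q\rangle\le3m^2-(2m^2-m)-m-(3m-2)=2n(2n-1).
\]
Now \eqref{Y} yields $n\le5$, a contradiction.

Suppose finally that $n\equiv2$ or $3\pmod5$, and let $R=(Q-1)(Q-5)+3f_5$. If $V\equiv0$ or $1\pmod5$, then $R\ge0$. Indeed, this is clear unless $2\le Q\le4$, and then $f_5\ge5-Q$ and $R\ge(5-Q)(4-Q)$. By \eqref{mod5} this covers the boundary points with $P=0$ or $P=3$.

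The other boundary points form a set of mean $2n$, and there $R\ge-4$. At neighbours of codewords $V\equiv4$, so $R\ge-3$. At codewords $f_5\ge1$, so $R\ge-1$. Altogether $M(R)\ge-14n-1=6-7m$. On the other hand, \eqref{products} gives
\[
M(R)\le(3m^2-3m+1)-6m^2+\tfrac52(m^2+1)+3m=\tfrac12(7-m^2).
\]
These two bounds are incompatible for $m\ge15$, that is, for $n\ge7$.
\end{proof}

\begin{main*}
There is an absolute constant $K$ with the following property. If $n\ge3$, $e\ge2$ and $B(n,e)$ tiles $\Z^n$, then $e\ge3$ and $n<Ke$.
\end{main*}

\begin{proof}
Theorem~\ref{th:two} gives $e\ge3$, and Theorem~\ref{th:high} then gives $n<Ke$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Radius $2$ is Theorem~\ref{th:two}. For a tiling with $e\ge2$ and $n\ge876$, the Main Theorem and the theorem of Horak and Kim give $n/K<e<\sqrt{2n+40}$. This is impossible for large $n$. In each of the finitely many other dimensions $n\ge3$, only finitely many radii can occur \cite{GW}.
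\end{proof}

\end{document}
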